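\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{observation}[lemma]{Observation}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\MON}{\mathrm{MON}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Locally correcting a monotone Boolean function\\ requires $2^{\Omega(\sqrt n)}$ queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A {\em local corrector} for monotonicity has oracle access to a function $f:\{0,1\}^n\to\{0,1\}$ that is close to monotone, and it evaluates, one point at a time, a monotone function that differs from $f$ on at most an $\epsilon$ fraction of the hypercube. Lange, Rubinfeld and Vasilyan gave a corrector that makes $n^{O(\sqrt{n\log(1/\epsilon)})}$ queries per point, and used it to learn monotone functions properly. To our knowledge, the published lower bounds for adaptive correctors with constant $\epsilon$ are only polynomial in $n$.

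We prove that every local corrector, adaptive or not, makes $2^{\Omega(\sqrt{n\log(1/\epsilon)})}$ queries. The known corrector is therefore optimal in both $n$ and $\epsilon$, up to a factor of $\log n$ in the exponent. The bound holds even if all but a $2^{-\Omega(n)}$ fraction of the values of $f$ are already correct.

We also show that a corrector making $q$ queries cannot guarantee agreement with $f$ on more than a $\frac12+O(\log(qn)/\sqrt n)$ fraction of the points. For polynomial $q$ this is tight, and it means that local correction is essentially no better than returning the best of the constants, the dictators and majority. Finally, the obstruction remains when the output need only be approximately monotone.

The proofs splice together two views of a random DNF. We analyze the splice through the {\em blind output} of an algorithm, which is its answer at a point after the terms satisfied by that point have been deleted.
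\end{abstract}

\section{Introduction}

Local correction of monotonicity is the following task. An algorithm has oracle access to a function $f:\{0,1\}^n\to\{0,1\}$ and holds a random seed. Given a point $x$, it makes a few queries to $f$ and returns a bit $g(x)$. The same seed is used for every $x$, and nothing else is remembered between calls. Whenever $f$ is close to monotone, the function $g$ should be monotone and close to $f$. This model is due to Saks and Seshadhri \cite{SS}, following Ailon, Chazelle, Comandur and Liu \cite{ACCL}, and it is a basic example of a local computation algorithm \cite{RTVX}.

Many questions about monotone functions can be answered with very few queries. About $\sqrt n$ queries suffice to test monotonicity \cite{KMS}. Under a promise of monotonicity, the total influence \cite{RRSSW} and the noise sensitivity \cite{RV} can be approximated up to $\sqrt n$ times faster than by sampling. A local corrector would enforce such a promise on imperfect data. Lange, Rubinfeld and Vasilyan \cite{LRV} gave a corrector that achieves additive error $\epsilon$ with $n^{O(\sqrt{n\log(1/\epsilon)})}$ queries. It yielded the first subexponential-time proper learner for monotone functions, and a real-valued version is used in the agnostic proper learner of \cite{LV}. Here we ask whether correction, like testing and estimation, can be done with far fewer queries. We show that it cannot.

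Exponential lower bounds are known for stricter forms of the task. The correctors studied in \cite{SS,BGJJRW} must reproduce a monotone input at every point. Those of \cite{AJMR} must approximate a real-valued monotone input at every point. Such bounds do not constrain a corrector that may give up on an $\epsilon$ fraction of the hypercube, and indeed \cite{LRV} gets below them in this way. Gergatsouli, Lucier and Tzamos \cite{GLT} allow an average loss, but they require that $g(x)\le\max_{y\preceq x}f(y)$ everywhere. Their $2^{\Omega(n)}$ bound depends on this requirement, because their hard inputs are almost constant.

For additive Hamming error, a corrector gives a tester, so the $n^{1/2-c}$ lower bound for testing \cite{CCCPS} applies to it. For non-adaptive algorithms, bounds as large as $2^{\Omega(n^{1/4})}$ are known for the related problem of tolerant testing \cite{PRW,CDLNS}. We know of no published superpolynomial bound for adaptive correctors with constant error.

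\subsection{Results}

We write $\dist(f,g)$ for the fraction of points on which $f$ and $g$ differ, and $\dist(f,\MON)$ for the distance from $f$ to the nearest monotone function. The function computed by a local algorithm $\A$ on input $f$ is denoted by $\A^f$. We call $\A$ an {\em $(\alpha,\epsilon)$-corrector} if, for every $f$ with $\dist(f,\MON)\le\alpha$, with probability at least $2/3$ the function $\A^f$ is monotone and $\dist(\A^f,f)\le\epsilon$. A smaller $\alpha$ makes the task easier. Our bounds already hold for
\[
\alpha_n=2^{-n/25}.
\]
They place no restriction on adaptivity, running time or seed length. The main result is:

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $n$ and all $2^{-n/50}\le\epsilon\le0.49$, every $(\alpha_n,\epsilon)$-corrector makes at least
\[
2^{\,c\sqrt{n\log(1/\epsilon)}}
\]
queries.
\end{theorem}

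The algorithm of \cite{LRV}, run on the truncated hypercube, is an $(\alpha,2\alpha+\epsilon)$-corrector for every $\alpha$, and it makes $n^{O(\sqrt{n\log(1/\epsilon)})}$ queries. So Theorem~\ref{thm:main} is tight throughout its range, up to a factor of $O(\log n)$ in the exponent.

With $2^{o(\sqrt n)}$ queries, the output cannot even keep a constant correlation with the input:

\begin{theorem}\label{thm:weak}
There is a constant $C$ such that, for all sufficiently large $n$ and all $q\ge1$, every $(\alpha_n,\epsilon)$-corrector that makes $q$ queries has
\[
\epsilon\ \ge\ \frac12-\frac{C\log(qn)}{\sqrt n}.
\]
\end{theorem}

O'Donnell and Wimmer \cite{OW} proved that every monotone function is within distance $\frac12-\Omega(\log n/\sqrt n)$ of one of the functions $0,1,x_1,\dots,x_n,\mathrm{Maj}$. A corrector can select among these using $O(n\log n)$ samples fixed by its seed. By Theorem~\ref{thm:weak}, no corrector with polynomially many queries improves on this advantage over $1/2$ by more than a constant factor. For larger $q$, standard learning arguments give the following counterpart.

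\begin{theorem}\label{thm:upper}
For all sufficiently large $n$, all $1\le k\le\sqrt n/4$ and all $\alpha\ge0$, there is an $\bigl(\alpha,\ \frac12-\frac{k}{2\sqrt n}+\alpha\bigr)$-corrector that makes $n^{O(k)}$ queries.
\end{theorem}

Thus the logarithm of the optimal query complexity is now known to within a factor of $O(\log n)$ in both regimes. It is about $\gamma\sqrt n$ for error $\frac12-\gamma$, when $\log n/\sqrt n\ll\gamma\le0.01$. It is about $\sqrt{n\log(1/\epsilon)}$ for error $\epsilon$ in the range of Theorem~\ref{thm:main}.

One might hope to escape these bounds by tolerating a small set of violations in the output. Our last theorem limits how small that set can be.

\begin{theorem}\label{thm:robust}
For every $\gamma\in(0,\frac12)$ there is a constant $C$ such that the following holds for all sufficiently large $n$. Let $1\le q\le2^{\sqrt n/C}$ and $\alpha_n\le\alpha\le(2q)^{-C}$. For every local algorithm $\A$ that makes $q$ queries there is a function $F$ with $\dist(F,\MON)\le\alpha$ such that, with probability at least $0.9$,
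\[
\dist(\A^F,F)>\tfrac12-\gamma\qquad\text{or}\qquad\dist(\A^F,\MON)>\alpha^{C}.
\]
\end{theorem}

In particular, a polynomial-query algorithm that keeps a constant correlation with its input must sometimes return a function that is $1/\poly(n)$-far from monotone.

\medskip\noindent
\textbf{Remark:} The hard inputs for Theorem~\ref{thm:weak} are $2^{-\Omega(n)}$-close to DNFs of width $O(\log(qn))$. They therefore have total influence $O(\log(qn))$ and noise sensitivity $NS_\delta=O(\delta\log(qn))$ (see \cite{OD}). So the theorem holds even if the corrector is promised these bounds.

\medskip\noindent
\textbf{Remark:} Suppose a corrector returns a real-valued monotone function within normalized $\ell_1$ distance $\epsilon$ of a Boolean input. Rounding at $1/2$ gives a Boolean monotone function within distance $2\epsilon$. Hence Theorem~\ref{thm:main} also applies to $\ell_1$ correction, as used in \cite{LV}.

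\subsection{Lower bound techniques}

We start from a random monotone DNF $f$ of width $t$, in which each possible term is present independently. This is the distribution that Blum, Burch and Langford \cite{BBL} used to show that a learner with $q$ queries has advantage $O(\log(qn)/\sqrt n)$. For $t=\sqrt n$ it is a variant of Talagrand's random function \cite{Tal}. As in the lower bounds of \cite{RV}, we truncate $f$ by setting it to one on the high levels.

Hardness of learning does not by itself say anything about correction. A corrector is told the point $x$ before it chooses its queries, and it can simply read $f(x)$. What we have to show is that it cannot afford to trust what it reads.

Take a random point $x$, and obtain $y\succeq x$ by turning on a random set $S$ of $t$ coordinates. Let $f^y$ be $f$ with all the terms satisfied by $y$ deleted. We build a single function $F$ that looks like $f$ to the algorithm started at $x$, and like $f^y$ to the algorithm started at $y$. To do so, we pick a random set $P$ of ones of $x$, and we apply the deletion only at points that have ones on most of $S$ and on most of $P$.

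The algorithm started at $x$ cannot find such a point. The set $P$ is hidden among the ones of $x$ and the set $S$ among its zeros, and a point below the truncation cannot cover most of both. The algorithm started at $y$ cannot find a deleted term. A query that keeps most of the ones of $y$ is subject to the deletion, and a query that drops many of them satisfies none of the deleted terms anyway. This step follows the pattern of the lower bound in \cite{GLT}, where two comparable points are also made to see two different functions through a hidden set. Arguments of that kind appear earlier in mechanism design \cite{CIL}.

Call $b(y)=\A^{f^y}(y)$ the {\em blind output} at $y$. If $\A^F$ is monotone, the splice forces $\A^f(x)\le b(y)$. In \cite{GLT}, the pointwise requirement on the output makes the answer at the upper point equal to zero. We have no pointwise requirement, and both $f$ and $f^y$ may be answered incorrectly on almost half of the hypercube. We use instead that $b(y)$ is independent of $f(y)$. A second moment argument shows that, for almost every fixed $f$, the function $b$ predicts $f$ only through the level of the point. So if the algorithm often answers one where $f=1$, then $b$ is often one where $f=1$, and hence also where $f=0$. But where $f=0$ nothing is deleted, and there $b$ is the actual output. The algorithm therefore errs at those points.

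The only substantial loss in this argument comes from the $t$ levels between $x$ and $y$, and from the dependence of $f$ on the level. It is an additive $O(t/\sqrt n)$ when $t\le\sqrt n$, and a factor of $e^{O(t^2/n)}$ for larger $t$. The argument works against $e^{\Omega(t)}$ queries, so the two estimates give Theorems~\ref{thm:weak} and~\ref{thm:main}. For Theorem~\ref{thm:robust} we observe that $F$ reveals little about the pair $(x,y)$, so no small set of repairs is likely to contain either point.

\subsection{Room for improvement?}

We do not close the factor of $\log n$ between the exponents of Theorem~\ref{thm:main} and of \cite{LRV}. Also, Theorem~\ref{thm:robust} needs $\alpha$ to be polynomially small in $1/q$. It does not give superpolynomial bounds for algorithms that are only asked to bring the distance to monotonicity from one constant down to a smaller constant.

\section{Preliminaries}

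\subsection{Definitions}

We identify a point of $\{0,1\}^n$ with the set of its ones. Thus $x\preceq y$ means $x\subseteq y$, and $|x|$ is the {\em level} of $x$. An expectation written $\E_x$, $\E_y$ or $\E_z$ is over a uniform point of the hypercube. Throughout, $n$ is sufficiently large. We put
\[
h=\lceil n/2\rceil,\qquad \mu_k=2^{-n}\binom nk .
\]
A level $k$ is {\em central} if $0.48n\le k\le0.52n$, and $X$ is the set of points on central levels.

\begin{definition}
A \textbf{deterministic local algorithm} $\A$ with $q$ queries assigns to each $x\in\{0,1\}^n$ a decision tree of depth at most $q$. The nodes of the tree query values of a function $f:\{0,1\}^n\to\{0,1\}$, and its leaves are labeled by bits. We denote by $\A^f(x)$ the label that is reached. A \textbf{local algorithm} is a probability distribution over deterministic ones.
\end{definition}

We will often use the following immediate fact. If $F$ agrees with $f$ on all the points queried in computing $\A^f(x)$, then $\A^F(x)=\A^f(x)$.

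\subsection{Standard estimates}

\begin{lemma}[Hoeffding \cite{Hoe}]\label{lem:hoeffding}
Let $Z$ be a subset of density $\rho$ in a finite set $U$, and let $R$ be a uniformly random $r$-element subset of $U$. For $\theta>0$, each of the events $|R\cap Z|\ge(\rho+\theta)r$ and $|R\cap Z|\le(\rho-\theta)r$ has probability at most $e^{-2\theta^2r}$. The same bounds hold for a sum of $r$ independent bits of mean $\rho$.
\end{lemma}

In particular $|X|\ge(1-2e^{-n/1250})2^n\ge2^{n-1}$. The sequence $\mu_k$ is unimodal, with maximum $\mu_h\le1/\sqrt n$. By Stirling's formula, for central $k$,
\begin{equation}\label{eq:binom}
\mu_k\ \ge\ n^{-1/2}\exp\bigl(-O(1+(k-h)^2/n)\bigr).
\end{equation}

\section{A corrector with a small advantage}

Here we prove Theorem~\ref{thm:upper}. The proof combines the Fourier approach of Bshouty and Tamon \cite{BT} with prediction by level, as in \cite{BBL}. It is not used in the lower bounds.

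\begin{lemma}\label{lem:net}
For $1\le k\le\sqrt n/4$ there is a family $\mathcal H$ of monotone functions, with $\log|\mathcal H|\le n^{O(k)}$, such that every monotone function is within distance $\frac12-k/\sqrt n$ of a member of $\mathcal H$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ contain every monotone function of the level alone. For each polynomial threshold function of degree at most $d$, where $d=O(k)$ is chosen below, let it also contain one nearest monotone function. These threshold functions have VC dimension at most $(n+1)^d$, so Sauer's lemma gives $\log|\mathcal H|\le n^{O(k)}$.

Let $f$ be monotone and let $\rho_j$ be its mean on level $j$. Among the edges between levels $j$ and $j+1$, the fraction on which $f$ changes is $\rho_{j+1}-\rho_j$. In particular $\rho_j$ is non-decreasing. Put $a=\sum_j\mu_j|\rho_j-\frac12|$. The indicator of $\rho_{|x|}\ge\frac12$ belongs to $\mathcal H$ and is at distance $\frac12-a$ from $f$. So we may assume that $a<k/\sqrt n$.

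Each of the tails $|x|\ge n/2+12\sqrt n$ and $|x|\le n/2-12\sqrt n$ has constant probability. Since $\rho_j$ is non-decreasing, it follows that $|\rho_j-\frac12|=O(k/\sqrt n)$ whenever $|j-n/2|\le12\sqrt n$. Let $\chi(j)$ equal one for $|j-n/2|\le10\sqrt n$, equal zero for $|j-n/2|\ge11\sqrt n$, and be linear in between. Put $\psi(x)=f(x)\chi(|x|)$. Writing $x^{\oplus i}$ for $x$ with coordinate $i$ flipped, we have
\[
4\sum_{U\subseteq[n]}|U|\,\widehat\psi(U)^2
=\sum_{i=1}^n\E_x\bigl(\psi(x)-\psi(x^{\oplus i})\bigr)^2
\le2+4\sum_j(n-j)\mu_j(\rho_{j+1}-\rho_j)=O(k).
\]
The last sum is over those $j$ for which both $j$ and $j+1$ are within $12\sqrt n$ of $n/2$, and we used $(n-j)\mu_j\le\sqrt n$.

For a suitable $d=O(k)$, the Fourier weight of $\psi$ above degree $d$ is therefore at most $0.01$. Also $\|f-\psi\|_2^2\le2e^{-200}$. So the degree-$d$ truncation of $\psi$ is within $0.11$ of $f$ in $L_2$, and rounding it at $1/2$ gives a threshold function within distance $0.05$ of $f$. The corresponding member of $\mathcal H$ is within distance $0.1\le\frac12-k/\sqrt n$ of $f$.
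\end{proof}

The corrector uses its seed to draw $O(n\log|\mathcal H|)$ uniform points, and it evaluates the member of $\mathcal H$ that agrees with the input most often on them. With probability at least $2/3$, all the empirical distances are accurate to within $1/(4\sqrt n)$. In that case the error is at most $\alpha+\frac12-\frac{k}{\sqrt n}+\frac1{2\sqrt n}$. This proves Theorem~\ref{thm:upper}.

\section{Lower bounding the query complexity}

The construction has two integer parameters $t$ and $m$, and two derived ones:
\[
2500\le t\le n/100,\qquad t\le m\le n/4,\qquad
\kappa=e^{-t/500},\qquad J=\lceil\kappa^{-2}\rceil .
\]
Note that $\kappa<1/100$ and $J\le2\kappa^{-2}$. Define $p$ by $(1-p)^{\binom ht}=\frac12$.

\medskip
\noindent\fbox{\parbox{0.975\textwidth}{
\textbf{Process $H(t,m)$}
\begin{enumerate}[noitemsep,topsep=2pt]
\item Form a family $\T$ of {\em terms} by including each $t$-element subset of $[n]$ independently with probability $p$. Let $f(z)=1$ if and only if $|z|>0.6n$ or $z$ contains a term.
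\item For $j=1,\dots,J$, independently of each other and of $\T$: pick a uniform $x_j\in X$, a uniform $t$-element set $S_j\subseteq[n]\setminus x_j$ and a uniform $m$-element set $P_j\subseteq x_j$. Put $y_j=x_j\cup S_j$ and
\[
W_j=\bigl\{z:\ |z|\le0.6n,\ \ |z\cap S_j|\ge0.8t,\ \ |z\cap P_j|\ge0.8m\bigr\}.
\]
\item Call a term $T$ {\em suppressed at $z$} if, for some $j$, both $T\subseteq y_j$ and $z\in W_j$. Let $F(z)=1$ if and only if $|z|>0.6n$ or $z$ contains a term that is not suppressed at $z$.
\end{enumerate}
}}
\medskip

\begin{observation}\label{obs:close}
The function $f$ is monotone, and $\dist(F,f)\le e^{-m/6}\le\kappa$ always holds.
\end{observation}

\begin{proof}
Monotonicity is clear. The two functions differ only on $\bigcup_jW_j$. By Lemma~\ref{lem:hoeffding}, a uniform point contains at least $0.8m$ elements of $P_j$ with probability at most $e^{-0.18m}$. Finally $Je^{-0.18m}\le2e^{m/250-0.18m}\le e^{-m/6}$.
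\end{proof}

Put $\lambda_k=\binom kt/\binom ht$. Since $p\le(\ln2)/\binom ht$, a point on level $k$ contains at most $\lambda_k$ terms in expectation. Let $\pi_k$ be the probability that $f$ is zero at a given point on level $k$. Then $\pi_k=2^{-\lambda_k}$ for $k\le0.6n$, and $\pi_k=0$ above that. From $\lambda_k=\prod_{i<t}\frac{k-i}{h-i}$ we get
\begin{equation}\label{eq:lambda}
\lambda_k\le(k/h)^t\quad\text{for }k\le h,
\qquad\qquad
|\ln\lambda_k|\le\frac{3t\,|k-h|}{n}\quad\text{for }k\ge0.48n .
\end{equation}
The second bound holds because all the numerators and denominators are at least $0.47n$.

The error that we will force on a corrector is essentially
\[
\tau_t=\sum_{k\text{ central}}\min\{\mu_k,\mu_{k+t}\}\cdot\min\Bigl\{1,\frac{\pi_{k+t}}{1-\pi_{k+t}}\Bigr\}\cdot(1-\pi_k).
\]

\begin{lemma}\label{lem:tau}
There is an absolute constant $C_0\ge1$ such that:
\begin{itemize}[noitemsep]
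\item[a)] $\tau_t\ge\frac12-C_0t/\sqrt n$ if $t\le\sqrt n$.
\item[b)] $\tau_t\ge\exp\bigl(-C_0(1+t^2/n)\bigr)$ for every $t\le n/100$.
\end{itemize}
\end{lemma}

This is a calculation, and we defer it to Appendix A.

In the next three statements, $\A$ is a deterministic local algorithm with $q\le1/\kappa$ queries. For a point $y$, let $\T(y)=\{T\in\T:T\subseteq y\}$. Let $f^y$ be defined like $f$, but from the family $\T\setminus\T(y)$. The \textbf{blind output} of $\A$ at $y$ is
\[
b(y)=\A^{f^y}(y).
\]
We also define the following function of $\T$:
\[
v(\T)=\Pr\bigl[\A^f(x_1)=1\text{ and }b(y_1)=0\ \big|\ \T\bigr].
\]

The proof rests on two main lemmas, which are proved in Subsections~\ref{sec:splice} and~\ref{sec:blind}. The first says that the algorithm does not notice the splice. The second says that an accurate algorithm often gives a larger answer at $x_1$ than its blind answer at $y_1$.

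\begin{lemma}[Splicing Lemma]\label{lem:splice}
With probability at least $1-\kappa/2$, both of the following hold:
\begin{itemize}[noitemsep]
\item[a)] For all $j\le J$ we have $\A^F(x_j)=\A^f(x_j)$ and $\A^F(y_j)=b(y_j)$.
\item[b)] $\dist(\A^F,\A^f)\le\kappa$.
\end{itemize}
\end{lemma}

\begin{lemma}[Blind Output Lemma]\label{lem:blind}
With probability at least $1-\kappa/2$ over $\T$,
\[
v(\T)\ \ge\ \tau_t-\dist(\A^f,f)-3\kappa .
\]
\end{lemma}

Say that pair $j$ is {\em violated} if $\A^F(x_j)=1$ and $\A^F(y_j)=0$. Since $x_j\subseteq y_j$, a violated pair shows that $\A^F$ is not monotone.

\begin{corollary}\label{cor:core}
Let $\eta>0$ and $J_0\le J$. The probability that $\dist(\A^F,F)\le\tau_t-5\kappa-\eta$ and none of the first $J_0$ pairs is violated is at most $\kappa+e^{-\eta J_0}$.
\end{corollary}

\begin{proof}
The conclusions of both lemmas hold except with probability $\kappa$. Suppose that they hold and that $\dist(\A^F,F)\le\tau_t-5\kappa-\eta$. By Lemma~\ref{lem:splice}(b) and Observation~\ref{obs:close}, we have $\dist(\A^f,f)\le\tau_t-3\kappa-\eta$. Hence $v(\T)\ge\eta$.

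Given $\T$, the events ``$\A^f(x_j)=1$ and $b(y_j)=0$'' are independent, and each has probability $v(\T)$. So the probability that $v(\T)\ge\eta$ and none of the first $J_0$ of them occurs is at most $e^{-\eta J_0}$. By Lemma~\ref{lem:splice}(a), each one that occurs gives a violated pair.
\end{proof}

\begin{corollary}\label{cor:exact}
For $2500\le t\le n/100$, there is no $(\alpha_n,\epsilon)$-corrector with $\epsilon\le\tau_t-6\kappa$ that makes at most $1/\kappa$ queries.
\end{corollary}

\begin{proof}
Take $m=\lfloor n/4\rfloor$, so that $\dist(F,\MON)\le e^{-m/6}\le\alpha_n$. A corrector succeeds on every such $F$ with probability at least $2/3$. By averaging, some fixing of its seed succeeds with probability at least $2/3$ over $H(t,m)$. But Corollary~\ref{cor:core}, with $\eta=\kappa$ and $J_0=J$, bounds this probability by $\kappa+e^{-1/\kappa}\le2\kappa<1/50$.
\end{proof}

We can now derive the two lower bounds for exact correction.

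\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $t=\lceil500\ln(qn)\rceil$, so that $\kappa\le1/(qn)$. If $t>\sqrt n$, the claimed bound is negative once $C$ is large enough. Otherwise, Corollary~\ref{cor:exact} and Lemma~\ref{lem:tau}(a) give
\[
\epsilon>\frac12-\frac{C_0t}{\sqrt n}-\frac6n=\frac12-O\Bigl(\frac{\log(qn)}{\sqrt n}\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q$ be the number of queries and let $\ell=\ln(1/\epsilon)\le n$. Since $\epsilon\le0.49$, Theorem~\ref{thm:weak} gives $q\ge2^{\Omega(\sqrt n)}$. This settles the case $\ell\le4C_0$.

Suppose that $\ell>4C_0$. Put $c_1=1/(1000C_0)$ and $t=\lfloor c_1\sqrt{n\ell}\rfloor$. Then $2500\le t\le c_1n$, and Lemma~\ref{lem:tau}(b) gives two bounds:
\[
\tau_t\ge e^{-C_0-C_0c_1^2\ell}\ge e^{-\ell/2}\ge2\epsilon,
\qquad\qquad
\tau_t\ge e^{-C_0-t/1000}\ge12\kappa .
\]
The last inequality holds for large $n$ because $t=\Omega(\sqrt n)$. Therefore $\epsilon\le\tau_t-6\kappa$, and Corollary~\ref{cor:exact} gives $q>e^{t/500}=2^{\Omega(\sqrt{n\ell})}$.
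\end{proof}

Theorem~\ref{thm:robust} needs one more step, which we give in Subsection~\ref{sec:robust}.

\subsection{Proof of Lemma \ref{lem:splice}}\label{sec:splice}

First we show that knowing $x_j$ does not help in finding $W_j$. For every fixed point $z$,
\begin{equation}\label{eq:hide}
\Pr[z\in W_j\mid x_j]\ \le\ e^{-0.08t}=\kappa^{40}.
\end{equation}
Indeed, we may assume that $|z|\le0.6n$. Then $z$ has density at most $0.6$ in at least one of the sets $x_j$ and $[n]\setminus x_j$. Apply Lemma~\ref{lem:hoeffding} with $\theta=0.2$, to $P_j$ in the first case and to $S_j$ in the second.

\paragraph{The view from $x_j$.}
Condition on $\T$ and on $x_1,\dots,x_J$. This fixes the queries made in computing $\A^f(x_j)$. By (\ref{eq:hide}), the probability that one of them lies in $\bigcup_iW_i$ is at most $qJ\kappa^{40}$. Outside this union, $F$ agrees with $f$. Hence
\[
\Pr[\A^F(x_j)\ne\A^f(x_j)]\le qJ\kappa^{40}.
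\]
The same argument applies to any fixed point in place of $x_j$. So the expectation of $\dist(\A^F,\A^f)$ is at most $qJ\kappa^{40}\le2\kappa^{37}$. By Markov's inequality, (b) fails with probability at most $2\kappa^{36}$.

\paragraph{The view from $y_j$.}
Write $y=y_j$, and note that $|y|\le0.53n$. Condition on $y$ and on $\T\setminus\T(y)$. This fixes $f^y$, and with it the queries made in computing $b(y)$. Under this conditioning:
\begin{itemize}[noitemsep]
\item Each $t$-element subset of $y$ is still a term with probability $p$.
\item By symmetry under permutations of the coordinates in $y$, the set $S_j$ is a uniform $t$-element subset of $y$, and $P_j$ is a uniform $m$-element subset of $y$. We use only these marginals.
\item The sets $W_i$ with $i\ne j$ have their original distribution.
\end{itemize}
Let $z$ be one of the queries. If $|z|>0.6n$, then $F(z)=f^y(z)=1$, so assume that $|z|\le0.6n$. By (\ref{eq:hide}), the point $z$ lies in some $W_i$ with $i\ne j$ with probability at most $J\kappa^{40}$. Suppose it lies in none of them. Then $F(z)=f^y(z)$ if $z\in W_j$, and $F(z)=f(z)$ if $z\notin W_j$. So $F(z)\ne f^y(z)$ requires two things: that $z\notin W_j$, and that $z\cap y$ contains a term. Whatever $z$ is, one of the two is unlikely:
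\begin{itemize}
\item If $|z\cap y|\ge0.9|y|$, then Lemma~\ref{lem:hoeffding} gives $\Pr[z\notin W_j]\le e^{-0.02t}+e^{-0.02m}\le2\kappa^{10}$.
\item If $|z\cap y|<0.9|y|\le0.477n$, then by (\ref{eq:lambda}) the expected number of terms in $z\cap y$ is at most $0.954^t\le\kappa^{10}$.
\end{itemize}
A union bound over the queries gives
\[
\Pr[\A^F(y_j)\ne b(y_j)]\le q\,(J\kappa^{40}+2\kappa^{10}).
\]

Summing over $j$, part (a) fails with probability at most $4qJ^2\kappa^{10}\le16\kappa^5$. Since $16\kappa^5+2\kappa^{36}\le\kappa/2$, the lemma follows.

\subsection{Proof of Lemma \ref{lem:blind}}\label{sec:blind}

Write $\pi(y)=\pi_{|y|}$ and
\[
\xi(y)=b(y)\bigl(1-f(y)-\pi(y)\bigr).
\]
We have $|\xi(y)|\le1$. The value $b(y)$ depends only on $\T\setminus\T(y)$ and the value $f(y)$ depends only on $\T(y)$, so $\xi(y)$ has mean zero. We first show that averages of $\xi$ are small for almost every individual $\T$.

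\begin{lemma}\label{lem:variance}
For every fixed function $u:\{0,1\}^n\to[0,1]$,
\[
\E_{\T}\Bigl[\bigl(\E_y[u(y)\xi(y)]\bigr)^2\Bigr]\ \le\ 2(q+1)2^{-t}.
\]
\end{lemma}

\begin{proof}
The left side equals $\E[u(y)u(y')\xi(y)\xi(y')]$, where $y$ and $y'$ are independent uniform points. Let $\tilde\xi(y')$ be the value that $\xi(y')$ takes when the family $\T$ is replaced by $\T\setminus\T(y)$. Given $y$, $y'$ and $\T\setminus\T(y)$, both $b(y)$ and $\tilde\xi(y')$ are fixed, while $1-f(y)-\pi(y)$ has mean zero. Therefore
\[
\E[u(y)u(y')\xi(y)\tilde\xi(y')]=0 .
\]

It remains to compare $\tilde\xi(y')$ with $\xi(y')$. This time fix $\T$ and $y'$, and let $y$ be random. The value $\xi(y')$ is determined by at most $q+1$ function values, namely $f(y')$ and the values of $f^{y'}$ queried in computing $b(y')$. Consider what happens to one of these values when the terms inside $y$ are deleted. A zero remains a zero, and a one above level $0.6n$ remains a one. Any other one is witnessed by a term $T$, which we can choose without looking at $y$. It can change only if $T\subseteq y$, and this has probability $2^{-t}$.

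Hence $\Pr[\tilde\xi(y')\ne\xi(y')]\le(q+1)2^{-t}$. The two values differ by at most $2$, which gives the bound.
\end{proof}

We now weight the levels to account for the shift from $x$ to $y$. For a point $x$ on a central level $k$, put
\[
w(x)=w_k=\min\Bigl\{1,\frac{\mu_{k+t}}{\mu_k}\Bigr\}\cdot\min\Bigl\{1,\frac{\pi_{k+t}}{1-\pi_{k+t}}\Bigr\}.
\]
For a point $y$ on level $k+t$, with $k$ central, put $\tilde w(y)=w_k\mu_k/\mu_{k+t}$. Both functions are zero at all other points. They take values in $[0,1]$, and they satisfy
\begin{equation}\label{eq:weights}
\E_x[w(x)(1-\pi(x))]=\tau_t,
\qquad\qquad
\tilde w(y)(1-\pi(y))\le\pi(y)\quad\text{for all }y.
\end{equation}

We apply Lemma~\ref{lem:variance} twice. The first time, we use the algorithm $\A$ and $u=(1+\tilde w)/2$. The second time, we use the algorithm that always answers one, and $u=w$. By Chebyshev's inequality, except with probability $4(q+1)2^{-t}\kappa^{-2}\le\kappa/2$, we have both
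\begin{equation}\label{eq:typical}
\bigl|\E_y[(1+\tilde w(y))\xi(y)]\bigr|\le2\kappa
\qquad\text{and}\qquad
\E_x[w(x)f(x)]\ge\tau_t-\kappa .
\end{equation}
Fix a family $\T$ that satisfies (\ref{eq:typical}), and write $g=\A^f$.

If $x\subseteq y$, then $f(x)\le f(y)$, and so
\[
g(x)f(x)\ \le\ g(x)(1-b(y))+b(y)f(y).
\]
Multiply this by $w(x)$, and average over a uniform $x$ and a point $y$ obtained by adding $t$ random new elements to $x$. Only $x\in X$ contributes. The first term on the right contributes at most $v(\T)$. Given that $|x|=k$, the point $y$ is uniform on level $k+t$, so the second term contributes $\E_y[\tilde w(y)b(y)f(y)]$. Thus
\begin{equation}\label{eq:up}
\E_x[w(x)g(x)f(x)]\ \le\ v(\T)+\E_y[\tilde w(y)b(y)f(y)].
\end{equation}

Next we pass from the ones of $f$ to its zeros. At every point we have the identity
\[
\tilde wf-(1-f)=\bigl(\tilde w(1-\pi)-\pi\bigr)-(1+\tilde w)(1-f-\pi).
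\]
The first bracket on the right is at most zero, by (\ref{eq:weights}). Multiplying by $b$, averaging and using (\ref{eq:typical}), we get
\begin{equation}\label{eq:across}
\E_y[\tilde w(y)b(y)f(y)]\ \le\ \E_y[b(y)(1-f(y))]+2\kappa\ =\ \E_y[g(y)(1-f(y))]+2\kappa .
\end{equation}
The equality holds because $f(y)=0$ implies that $\T(y)$ is empty, so that $f^y=f$ and $b(y)=g(y)$.

Finally, we count the two kinds of errors of $g$:
\begin{align*}
\dist(g,f)&\ \ge\ \E_x[w(x)f(x)(1-g(x))]+\E_y[g(y)(1-f(y))]\\
&\ \ge\ \E_x[w(x)f(x)]-v(\T)-2\kappa\\
&\ \ge\ \tau_t-v(\T)-3\kappa .
\end{align*}
The second line uses (\ref{eq:up}) and (\ref{eq:across}), and the third uses (\ref{eq:typical}). This proves Lemma~\ref{lem:blind}.

\subsection{Proof of Theorem \ref{thm:robust}}\label{sec:robust}

Put
\[
t=\lceil500\ln(200q/\gamma)\rceil,\qquad m=\lceil6\ln(1/\alpha)\rceil,\qquad J_0=\lceil10/\gamma\rceil .
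\]
Then $t\ge2500$, $\kappa\le\gamma/(200q)$ and $J_0\le J$. If $C$ and $n$ are large enough in terms of $\gamma$, the hypotheses on $q$ and $\alpha$ give
\[
t\le\frac{\gamma\sqrt n}{4C_0},\qquad t\le m\le n/4,\qquad m\le7\ln(1/\alpha).
\]
Draw $F$ from $H(t,m)$. By Observation~\ref{obs:close} we always have $\dist(F,\MON)\le\alpha$. By averaging, it suffices to show that each deterministic $\A$ satisfies the conclusion with probability at least $0.9$ over $F$.

Lemma~\ref{lem:tau}(a) gives $\tau_t\ge\frac12-\gamma/4$. Apply Corollary~\ref{cor:core} with $\eta=\gamma/2$. Except with probability $\kappa+e^{-5}\le0.01$, either $\dist(\A^F,F)>\frac12-\gamma$ or one of the first $J_0$ pairs is violated.

Let $D$ be a smallest set of points at which $\A^F$ can be changed to make it monotone, chosen by a fixed rule. It contains a point of every violated pair. So it is enough to prove that
\begin{equation}\label{eq:goal}
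\Pr\bigl[\,|D|\le\alpha^C2^n\text{ and }D\cap\{x_j,y_j\}\ne\emptyset\text{ for some }j\le J_0\,\bigr]\ \le\ 0.03 .
\end{equation}

We will use the following bound, valid for $k\ge0.48n$ and $r\le n/4$:
\begin{equation}\label{eq:ratio}
\binom nr\Big/\binom kr=\prod_{i<r}\frac{n-i}{k-i}\le\Bigl(\frac{0.75}{0.23}\Bigr)^r\le4^r .
\end{equation}

We first discard two unlikely events. By (\ref{eq:ratio}), the expected number of terms is at most $\lambda_n\le4^t$. So $|\T|\le100\cdot4^t$ except with probability $0.01$. Next, for $B>0$ we have $|x_j|\le n/2+B\sqrt n$ except with probability $2e^{-2B^2}$. In that case, since $t\le\sqrt n$, the bounds (\ref{eq:lambda}) show that the expectation of $|\T(y_j)|$ given $y_j$ is at most $e^{3(B+1)}$. By Markov's inequality there is an integer $K$, depending only on $\gamma$, such that $|\T(y_j)|\le K$ for all $j\le J_0$, except with probability $0.01$.

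The function $F$, and with it the set $D$, is determined by $\T$ and the triples $G_i=(\T(y_i),P_i,S_i)$ for $i\le J$. Fix an index $j\le J_0$, a family $\T$ of at most $100\cdot4^t$ terms, and all the triples $G_i$ with $i\ne j$. Then $D$ is a function of $G_j$ alone. For every point $x$ and every triple $G$, the definition of the process and (\ref{eq:ratio}) give
\[
\Pr[x_j=x\text{ and }G_j=G]\ \le\ \frac{2}{2^n}\cdot\frac{4^m}{\binom nm}\cdot\frac{4^t}{\binom nt}.
\]
There are at most $(|\T|+1)^K\binom nm\binom nt$ triples whose first entry has at most $K$ terms. For a fixed triple, the map from $x_j$ to $y_j$ is injective. So if the triple gives $|D|\le\alpha^C2^n$, then at most $2\alpha^C2^n$ values of $x_j$ make $\{x_j,y_j\}$ meet $D$. Summing over these choices,
\[
\Pr\bigl[\,|\T(y_j)|\le K,\ \ |D|\le\alpha^C2^n,\ \ D\cap\{x_j,y_j\}\ne\emptyset\,\bigr]
\ \le\ 4\,(100\cdot4^t+1)^K\,16^m\,\alpha^C .
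\]
Since $t\le m\le7\ln(1/\alpha)$, the right side is at most $\alpha^{C-O(K)}$. This is below $0.01/J_0$ when $C$ is large enough in terms of $\gamma$. A union bound over $j\le J_0$ and the two discarded events gives (\ref{eq:goal}), and the theorem follows.

\section*{Appendix A}

\subsection*{Proof of Lemma \ref{lem:tau}(a)}

By unimodality,
\[
\sum_k\max\{\mu_k-\mu_{k+t},0\}\ \le\ t\sum_k\max\{\mu_k-\mu_{k+1},0\}\ =\ t\mu_h\ \le\ \frac t{\sqrt n}.
\]
Therefore
\[
\sum_{k\text{ central}}\min\{\mu_k,\mu_{k+t}\}\ \ge\ 1-\frac t{\sqrt n}-2e^{-n/1250}.
\]

The derivative of $s\mapsto2^{-e^s}$ is at most $1/e$ in absolute value. So (\ref{eq:lambda}) gives $|\pi_j-\frac12|\le2t|j-h|/n$ for $0.48n\le j\le0.6n$. We also have $\min\{1,\frac{\pi}{1-\pi}\}\ge1-4|\pi-\frac12|$ for every $\pi\in(0,1)$. Hence, for central $k$,
\[
\min\Bigl\{1,\frac{\pi_{k+t}}{1-\pi_{k+t}}\Bigr\}(1-\pi_k)
\ \ge\ \frac12-\Bigl|\pi_k-\frac12\Bigr|-4\Bigl|\pi_{k+t}-\frac12\Bigr|
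\ \ge\ \frac12-\frac{10t\,(|k-h|+t)}n .
\]
Since $\sum_k\mu_k|k-h|\le\sqrt n$ and $t\le\sqrt n$, we conclude that
\[
\tau_t\ \ge\ \frac12\Bigl(1-\frac t{\sqrt n}-2e^{-n/1250}\Bigr)-\frac{20t}{\sqrt n}\ =\ \frac12-O\Bigl(\frac t{\sqrt n}\Bigr).
\]

\subsection*{Proof of Lemma \ref{lem:tau}(b)}

All the summands in $\tau_t$ are non-negative. Keep only those with $h-t-\sqrt n\le k\le h-t$. There are at least $\sqrt n$ such levels, and they are central because $t\le n/100$. Each has $k+t\le h$, so $\mu_{k+t}\ge\mu_k$ and $\pi_{k+t}\ge\frac12$. The corresponding summand therefore equals $\mu_k(1-\pi_k)$.

Since $\lambda_k\le1$, the bounds (\ref{eq:lambda}) give
\[
1-\pi_k=1-2^{-\lambda_k}\ \ge\ \frac{\lambda_k}2\ \ge\ \frac12\exp\Bigl(-\frac{3t(t+\sqrt n)}n\Bigr).
\]
By (\ref{eq:binom}), we have $\mu_k\ge n^{-1/2}\exp(-O(1+t^2/n))$. Summing over these levels and using $t/\sqrt n\le1+t^2/n$, we obtain $\tau_t\ge\exp(-O(1+t^2/n))$.

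\end{document}
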